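\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Zero-cycles on varieties of low degree over local fields}
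\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C25 (Primary), 11D88, 14G20, 14M22, 19L47 (Secondary)}
\keywords{Zero-cycles, $R$-equivalence, complete intersections, local fields, equivariant $K$-theory}

\begin{abstract}
Let $X\subset\PP^n$ be defined by forms of degrees $d_1,\ldots,d_r$ over a $p$-adic field, and assume that $\sum d_t^2\leq n$. We prove that every zero-cycle of degree zero on $X$ is rationally equivalent to zero. This answers a question of Colliot-Th\'el\`ene. There is no restriction on $p$, on the singularities of $X$ or on its reduction, and the $p$-primary part of the Chow group is included. The same holds over local and global fields of positive characteristic and, with the appropriate exponent, over all function fields over finite or local fields. The proof combines a multigraded version of Warning's second theorem for congruences modulo powers of a uniformizer with a computation on a toric parameter space for chains of rational curves.
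\end{abstract}

\maketitle

\section{Introduction}

\subsection{Varieties of low degree}

Let $E$ be a field, and let $F_1,\ldots,F_r$ be forms over $E$ in $n+1$ variables, of degrees $d_1,\ldots,d_r\geq1$. They define a closed subscheme
\[
X:=V(F_1,\ldots,F_r)\subset\PP^n_E.
\]
We write $\CH_0(X)$ for the group of zero-cycles modulo rational equivalence and $A_0(X)$ for the kernel of the degree map $\CH_0(X)\to\ZZ$. Two points of $X(E)$ are called \emph{$R$-equivalent} if they can be joined by a chain of rational points, any two consecutive ones being the images of $0$ and $\infty$ under a morphism $\PP^1_E\to X$. Such points have the same class in $\CH_0(X)$.

If $E$ is algebraically closed and $\sum d_t\leq n$, then $A_0(X)=0$, by work of Roitman (\cite{Roitman}). Over a $p$-adic field this fails already for cubic surfaces. The stronger inequality
\begin{equation}\label{eq:low}
d_1^2+\ldots+d_r^2\leq n
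\end{equation}
is the one which occurs in the theory of Tsen and Lang (\cite{Lang}) for fields of dimension two, and in the work of de Jong and Starr on rational simple connectedness. The following problem belongs to the questions on such varieties raised by Colliot-Th\'el\`ene in \cite[\S 11]{CT}.

\begin{problem}\label{prob:main}
Let $E$ be a $p$-adic field and $X$ a smooth complete intersection satisfying \eqref{eq:low}. Is $A_0(X)=0$?
\end{problem}

The case of one quadric is classical, and intersections of two quadrics are studied in \cite{CSS} and \cite{PS}. Madore (\cite{Madore}) proved that $A_0(X)=0$ for smooth cubic hypersurfaces with $n\geq11$. Koll\'ar and Szab\'o (\cite{KS}) proved it for varieties with good, separably rationally connected reduction. Over $\mathbb{C}((t))$ and over function fields of complex curves, which are fields of dimension one, Pirutka (\cite{Pirutka}) showed that \eqref{eq:low} implies the triviality of both $R$-equivalence and $A_0(X)$.

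\subsection{The main result}

Let $K$ be a finite field or a non-archimedean local field. For a finitely generated extension of $K$ of transcendence degree $m\geq0$ we set
\[
\delta:=\begin{cases}m+1,&\text{if $K$ is finite,}\\ m+2,&\text{if $K$ is local.}\end{cases}
\]

\begin{theorem}\label{thm:main}
Let $E/K$ be finitely generated, of transcendence degree $m$. Let $X\subset\PP^n_E$ be defined by forms of degrees $d_1,\ldots,d_r$, where
\begin{equation}\label{eq:main}
d_1^\delta+\ldots+d_r^\delta\leq n.
\end{equation}
Then the degree map $\CH_0(X)\to\ZZ$ is an isomorphism.
\end{theorem}

For $\delta=2$ the theorem applies to $p$-adic fields, to $\FF_q((t))$ and to global function fields. In particular, Problem \ref{prob:main} has a positive answer.

\begin{remark}
\begin{enumerate}[(i)]
\item The scheme $X$ need not be smooth, reduced or of the expected dimension.
\item Our subject is the injectivity of the degree map. Its surjectivity is needed for this, and is obtained along the way. For hypersurfaces, surjectivity is the property $C_\delta^0$ of Kato and Kuzumaki (\cite{KK}); see \cite{Wittenberg} and \cite{GK} for work on these properties, and \cite{HB}, \cite{Leep} for systems of quadrics.
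\end{enumerate}
\end{remark}

We prove Theorem \ref{thm:main} one prime at a time. Let $\ell$ be any prime number, possibly equal to the residue characteristic. Let $K_\ell$ be the union of all unramified extensions of $K$ of degree prime to $\ell$. (Every extension of a finite field counts as unramified.)

\begin{theorem}\label{thm:R}
Let $L/K_\ell$ be finitely generated, of transcendence degree $m$, and let $X\subset\PP^n_L$ be defined by forms whose degrees satisfy \eqref{eq:main}. Then $X(L)$ is nonempty, and any two of its points are $R$-equivalent.
\end{theorem}

We do not decide whether $R$-equivalence is already trivial over the field $E$ of Theorem \ref{thm:main}.

\subsection{Homogeneous congruences}\label{subsec:intro_congruences}

Let $\OO$ be a complete discrete valuation ring, with uniformizer $\pi$, normalized valuation $v$ and residue field $k$. We assume that $k$ is an infinite algebraic extension of $\FF_p$, and that the degree of every finite extension of $k$ is a power of $\ell$. By the Lang--Weil estimates, the rational points of a geometrically integral $k$-variety are Zariski dense.

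Let $\Lambda$ be a free abelian group of finite rank. We write $\R:=\ZZ[\Lambda]$ for its group ring, with basis $(z^w)_{w\in\Lambda}$. We grade $\OO[x_1,\ldots,x_N]$ by giving $x_a$ a weight $w_a\in\Lambda$ which is \emph{primitive}, i.e.\ part of a basis of $\Lambda$. For $\mu\in\ZZ_{\geq0}^N$ we set
\[
\Gamma_\mu:=\pi^{\mu_1}\OO\times\ldots\times\pi^{\mu_N}\OO,\qquad P_\mu:=\prod_{a=1}^N(1-z^{w_a})^{\mu_a}\in\R.
\]

\begin{theorem}\label{thm:congruences}
Let $\Phi_1,\ldots,\Phi_s\in\OO[x_1,\ldots,x_N]$ be homogeneous, of weights $\beta_1,\ldots,\beta_s$, and let $n_1,\ldots,n_s\geq0$. Assume that
\[
\{x\in\OO^N\mid v(\Phi_j(x))\geq n_j\text{ for all $j$}\}\subset\bigcup_{\mu\in\Sigma}\Gamma_\mu
\]
for a finite set $\Sigma\subset\ZZ_{\geq0}^N$. Then $\prod_j(1-z^{\beta_j})^{n_j}$ lies in the ideal $\mathfrak a\subset\R$ generated by $\ell$ and the $P_\mu$, $\mu\in\Sigma$.
\end{theorem}

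Like Warning's second theorem, this says that a set of solutions cannot be too small. The proof is a d\'evissage modulo $\ell$, of the kind used for Euler characteristics in \cite{ELW} and \cite{Wittenberg}, applied to the $\pi$-adic digits of $x$ as in \cite{Lang}. The difficult case is mixed characteristic with $\ell=p$. Then the digits of $\Phi_j(x)$ involve $p$-power roots of the digits of $x$, and clearing these roots destroys all information modulo $p$. We avoid the roots by changing coordinates before each new congruence is imposed. What makes this possible without resolution of singularities is a theorem of Gabber and Ramero on valuation rings. This occupies \S\ref{sec:modifications} and \S\ref{sec:congruences}.

In \S\ref{sec:chains} we apply Theorem \ref{thm:congruences} to the equations for a chain of rational curves of degree $e$ joining two given points. Chains of lines do not suffice in the range \eqref{eq:main}, see \S\ref{subsec:no_lines}. We take for $e$ a large power of $\ell$.

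\section{Modifications of graded rings}\label{sec:modifications}

\subsection{Definitions and conventions}\label{subsec:conventions}

We keep the notation of \S\ref{subsec:intro_congruences}. All gradings are by $\Lambda$, and $\TT:=\Spec k[\Lambda]$ is the corresponding torus. For a $k$-scheme $U$ of finite type with an action of $\TT$, let $G(U)$ be the Grothendieck group of equivariant coherent sheaves. It is an $\R$-module, normalized so that $[R/g]=(1-z^w)[R]$ if $U=\Spec R$ and $g$ is a nonzerodivisor of weight $w$. By an \emph{affine bundle} we mean an equivariant torsor under an equivariant vector bundle.

We use proper pushforward, flat pullback and the localization sequence, together with the following standard facts, see \cite{Thomason}.
\begin{enumerate}[(i)]
\item For a graded ring $R$, the $\R$-module $G(\Spec R)$ is generated by the classes $[R/\mathfrak p]$, where $\mathfrak p$ runs over the homogeneous prime ideals.
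\item Pullback along an affine bundle is an isomorphism.
\item Let $\f$ be a finite sequence of homogeneous functions on $U$, with zero scheme $Y$. The alternating sum of the Koszul homology sheaves defines a map $\f^!:G(U)\to G(Y)$, which commutes with proper pushforward and flat pullback.
\end{enumerate}

\subsection{Lifting to first order}

The following result is \cite[Theorem 6.5.8 (ii) and Corollary 6.5.21]{GR}. For its use as a substitute for resolution of singularities, compare \cite{KM}.

\begin{theorem}[Gabber--Ramero]\label{thm:GR}
Let $V$ be a valuation ring containing the perfect field $k$. Then $H_1(L_{V/k})=0$, and the $V$-module $\Omega_{V/k}$ is flat.
\end{theorem}

\begin{proposition}\label{prop:lifting}
Let $R$ be a finitely generated graded $k$-algebra which is a domain, and let $U=\Spec R$. There exist an equivariant projective birational morphism $U_1\to U$, with $U_1$ integral, and an affine bundle $U_2=\Spec R_2\to U_1$ with the following property. If $B\to R_2$ is a surjection of graded $k$-algebras whose kernel has square zero, then $R\to R_2$ lifts to a graded homomorphism $R\to B$.
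\end{proposition}

\begin{proof}
Write $R=k[T]/(g_1,\ldots,g_c)$, with homogeneous variables $T=(T_i)$ and homogeneous $g_b$. A quotient of two homogeneous elements of $R$ will be called a homogeneous fraction.

Let $W\supset R$ be a valuation ring of $\Frac R$. Let $V\subset W$ be the graded subring spanned by the homogeneous fractions lying in $W$, and let $\m\subset V$ be spanned by those which are not units. Every nonzero homogeneous element of $V/\m$ is invertible, so $\m$ is prime. Dividing a nonzero element of $V$ by one of its homogeneous components of least value gives an element of $V\setminus\m$. Hence $V_\m$ is a valuation ring.

Let $P$ be the polynomial ring over $k[T]$ with one variable for each homogeneous element of $V$, and let $I$ be the kernel of $P\to V$. By Theorem \ref{thm:GR} the sequence
\begin{equation}\label{eq:conormal}
0\to(I/I^2)_\m\to\Omega_{P/k}\otimes_PV_\m\to\Omega_{V_\m/k}\to0
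\end{equation}
is exact and its last term is flat. So it is pure. Consider the linear system
\begin{equation}\label{eq:linear}
g_b=\sum_i\frac{\partial g_b}{\partial T_i}\,h_i,\qquad b=1,\ldots,c,
\end{equation}
with unknowns $h_i\in I/I^2$. It has the solution $h_i=dT_i$ in the middle term of \eqref{eq:conormal}, and therefore it has a solution in $(I/I^2)_\m$. The obstruction to solving it in $I/I^2$ is a homogeneous element of a graded $V$-module. Its annihilator is homogeneous and not contained in $\m$, hence is the unit ideal. So \eqref{eq:linear} can be solved, and we obtain $h_i\in I$ with $g_b(T-h)\in I^2$ for all $b$.

These relations involve finitely many variables of $P$. Let $S_W\subset W$ be the corresponding finite set of homogeneous fractions. If $C$ is an $R[S_W]$-algebra and $C'\to C$ is a square-zero extension of $k$-algebras, we lift the variables to $C'$ arbitrarily. Then $T\mapsto T-h$ defines a lift $R\to C'$.

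The Riemann--Zariski space of $R$ is quasi-compact. So there are finitely many sets $S_1,\ldots,S_u$ of the form $S_W$ such that every valuation ring of $\Frac R$ containing $R$ contains one of them. Their elements define an equivariant rational map from $U$ to a product of projective lines. Let $U_1$ be the closure of its graph. Every local ring of $U_1$ is dominated by a valuation ring, and therefore contains one of the $S_i$. Following Jouanolou, we let $U_2\to U_1$ be the pullback of the product of the affine bundles $(\PP^1\times\PP^1)\setminus\Delta\to\PP^1$, where $\Delta$ is the diagonal. Then $U_2$ is affine.

Now let $B\to R_2$ be given, with kernel $M$, and lift the $T_i$ to homogeneous elements of $B$. Correcting these lifts so that the $g_b$ vanish amounts to solving a finite linear system in the $R_2$-module $M$. By the above, it is solvable locally on $U_2$. Hence it is solvable, and taking homogeneous components gives a homogeneous solution.
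\end{proof}

\subsection{Towers}\label{subsec:towers}

We fix an integer $b\geq1$ which bounds all entries of all $\mu\in\Sigma$. Let $J$ be the affine space over $k$ with coordinates $y_{a,i}$ of weight $w_a$, for $1\leq a\leq N$ and $0\leq i<b$. We identify $G(J)$ with $\R$. For $\mu\in\Sigma$, the subspace
\[
J_\mu:=\{y_{a,i}=0\text{ for all $a$ and all }i<\mu_a\}\subset J
\]
has class $P_\mu$.

\begin{definition}\label{def:tower}
A \emph{tower} is a triple $(U,\chi,\f)$, consisting of an equivariant $J$-scheme $U$, an $\R$-linear map $\chi:G(U)\to\R$ and a sequence $\f$ of homogeneous functions on $U$, which is obtained from $(J,\mathrm{id},\emptyset)$ by finitely many operations of the following kinds.
\begin{enumerate}[(a)]
\item For a proper equivariant morphism $g:U'\to U$, pass to $(U',\chi\circ g_*,g^*\f)$.
\item For an affine bundle $g:U'\to U$, pass to $(U',\chi\circ(g^*)^{-1},g^*\f)$.
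\item Apply (b) to $U'=U\times\AA^1$, with a coordinate $V$ of some weight $w$, and then append $V^q-h$ to the sequence. Here $q$ is a power of $p$ and $h$ is a function on $U$ of weight $qw$.
\end{enumerate}
We write $Y\subset U$ for the zero scheme of $\f$.
\end{definition}

\begin{lemma}\label{lem:tower}
Let $(U,\chi,\f)$ be a tower.
\begin{enumerate}[(i)]
\item If $k'/k$ is a finite extension, then $\chi$ maps the image of the pushforward $G(U_{k'})\to G(U)$ into $[k':k]\R$.
\item If $\mu\in\Sigma$ and every point of $Y$ lies over $J_\mu$, then $\chi(G(U))\subset P_\mu\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for $J$. It is preserved by the three operations, because pushforward from $k'$ to $k$ commutes with $g_*$ and $g^*$.

For (ii), let $Y^\circ\subset Y$ be the open part lying over $J\setminus J_\mu$. We prove the following stronger statement by induction: if $\alpha\in G(U)$ and $(\f^!\alpha)|_{Y^\circ}=0$, then $\chi(\alpha)\in P_\mu\R$. For $U=J$ this follows from the localization sequence. It is preserved by (a), since $g_*$ commutes with $\f^!$ and with restriction to open subsets. It is preserved by (b), since pullback along an affine bundle over $Y^\circ$ is injective.

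In Case (c), let $\f'$ be the new sequence and $Y'$ its zero scheme. The projection $\rho:Y'\to Y$ is finite and free, with basis $1,V,\ldots,V^{q-1}$. Therefore
\[
\rho_*\f'^!g^*\alpha=\f^!(\theta\alpha),\qquad\theta:=1+z^w+\ldots+z^{(q-1)w}.
\]
If $\f'^!g^*\alpha$ vanishes on $Y'^\circ$, the induction hypothesis gives $\theta\chi(\alpha)\in P_\mu\R$. As the $w_a$ are primitive, the factors $1-z^{w_a}$ of $P_\mu$ are prime elements of $\R$. None of them divides $\theta$, because the augmentation $\R\to\ZZ$ maps $\theta$ to $q\neq0$. We conclude that $\chi(\alpha)\in P_\mu\R$.
\end{proof}

Note that the last step takes place over $\ZZ$, before we reduce modulo $\ell$. This is why the case $\ell=p$ causes no trouble.

\section{Homogeneous congruences}\label{sec:congruences}

The goal of this section is to prove Theorem \ref{thm:congruences}.

\subsection{Models}

For a perfect $k$-algebra $S$ we set $\OO_S:=W(S)\otimes_{W(k)}\OO$ if $\OO$ has characteristic zero, and $\OO_S:=S[[\pi]]$ otherwise. Every element of $\OO_S$ has a unique Teichm\"uller expansion $\sum_i[s_i]\pi^i$. We call the $s_i\in S$ its \emph{digits}.

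Suppose that $S$ is the perfection of a graded ring, so that it is graded by $\Lambda[1/p]$. We say that an element of $\OO_S$ has weight $w$ if all its digits do. Equivalently, the map induced by the coaction $S\to S[\Lambda[1/p]]$ multiplies it by $[z^w]$. This shows that the elements of weight $w$ form an $\OO$-module, and that weights add under multiplication.

\begin{definition}\label{def:model}
A \emph{model} consists of
\begin{enumerate}[(i)]
\item a tower $(U,\chi,\f)$, where $U=\Spec R$ is affine and integral;
\item a graded presentation $R=\OO[T]/I$, with finitely many homogeneous variables $T=(T_i)$ (so $\pi\in I$);
\item polynomials $\xi_1,\ldots,\xi_N\in\OO[T]$ of weights $w_1,\ldots,w_N$;
\item a weight-preserving $\OO$-algebra homomorphism $\tau:\OO[T]\to\OO_S$, where $S$ is the perfection of $R/(\f)$, which lifts the natural map $\OO[T]\to S$ and satisfies
\begin{equation}\label{eq:tau}
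\tau(\xi_a)=\sum_{i<b}[y_{a,i}]\pi^i,\qquad a=1,\ldots,N.
\end{equation}
\end{enumerate}
The model has \emph{level} $\nu=(\nu_1,\ldots,\nu_s)$ if $\Phi_j(\xi)\in I^{\nu_j}$ for all $j$.
\end{definition}

There is an obvious model of level $0$ with $U=J$. Its variables are the $y_{a,i}$, we have $I=(\pi)$ and $\xi_a=\sum_iy_{a,i}\pi^i$, and $\tau$ maps each variable to its Teichm\"uller representative. A model can be \emph{restricted} to any invariant integral closed subscheme of $U$, by Operation (a) and by enlarging $I$. Restriction preserves the level.

\begin{lemma}\label{lem:improve}
Given a model of level $\nu$, there exist an equivariant projective birational morphism $g:U_1\to U$ and a second model $(U',\chi',\f',I',\xi',\tau')$ such that $\chi'[\OO_{U'}]=\chi(g_*[\OO_{U_1}])$ and
\begin{equation}\label{eq:improve}
\Phi_j(\xi')\in(\pi^{\nu_j})+I'^{\,\nu_j+1},\qquad j=1,\ldots,s.
\end{equation}
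\end{lemma}

\begin{proof}
Let $U_2=\Spec R_2\to U_1\to U$ be as in Proposition \ref{prop:lifting}. It is a tower, by Operations (a) and (b). Choose a graded presentation $R_2=\OO[T']/I_2$, and apply the proposition to $B:=\OO[T']/((\pi)+I_2^2)$. We obtain polynomials $h_i\in\OO[T']$, of the same weight as $T_i$ and with the same image in $R_2$, such that the substitution $T_i\mapsto h_i$ maps $I$ into $(\pi)+I_2^2$.

For each $i$ we introduce a variable $V_i$ of the same weight as $T_i$, and we set
\[
U':=\Spec R_2[V],\qquad I':=I_2\cdot\OO[T',V].
\]
Define $\psi:\OO[T]\to\OO[T',V]$ by $\psi(T_i):=h_i+\pi V_i$, and let $\xi':=\psi(\xi)$. Then $\psi(I)\subset(\pi)+I'^2$. Since $\pi\in I'$, taking powers gives \eqref{eq:improve}.

It remains to define $\f'$ and $\tau'$. Let $S_2$ be the perfection of $R_2/(\f)$, and let $\sigma:\OO[T']\to\OO_{S_2}$ map each variable to its Teichm\"uller representative. In $\OO_{S_2}$ we can write
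\[
\tau(T_i)-\sigma(h_i)=\pi\eta_i,
\]
where $\eta_i$ has the same weight as $T_i$. For a large power $q$ of $p$, the $q$th power of the reduction $\bar\eta_i\in S_2$ is the image of a homogeneous element $c_i\in R_2$. We make $U'$ a tower by Operation (c), appending the functions $V_i^q-c_i$. The perfection of $R_2[V]/(\f')$ is then $S_2$, with $V_i\mapsto\bar\eta_i$. Let $\tau'$ be the extension of $\sigma$ given by $V_i\mapsto\eta_i$. Then $\tau'\circ\psi=\tau$, so \eqref{eq:tau} holds for $\xi'$. The formula for $\chi'[\OO_{U'}]$ follows from Definition \ref{def:tower}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:congruences}}

For $0\leq\nu_j\leq n_j$ we set
\[
E_\nu:=\prod_j(1-z^{\beta_j})^{n_j-\nu_j}.
\]
We call a model of level $\nu$ \emph{essential} if $E_\nu\cdot\chi(G(U))\not\subset\mathfrak a$. Assume that the theorem is false. Then the obvious model of level $0$ is essential.

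We call an essential model \emph{minimal} if none of its restrictions to a strictly smaller subscheme is essential. By noetherian induction, every essential model restricts to a minimal one. For a minimal model, \S\ref{subsec:conventions} (i) shows that $E_\nu\chi$ maps all classes supported on a nowhere dense closed subset into $\mathfrak a$, whereas $E_\nu\chi[\OO_U]\notin\mathfrak a$. It follows that
\begin{equation}\label{eq:minimal}
E_\nu\cdot\chi(g_*[\OO_{U_1}])\notin\mathfrak a
\end{equation}
for every equivariant proper birational morphism $g:U_1\to U$.

\begin{lemma}
There exists an essential model of level $(n_1,\ldots,n_s)$.
\end{lemma}

\begin{proof}
Take a minimal essential model of level $\nu$, and suppose that $\nu_j<n_j$ for some $j$. Let $\nu'$ be obtained from $\nu$ by increasing $\nu_j$ by one. We apply Lemma \ref{lem:improve} and write
\[
\Phi_j(\xi')\equiv\pi^{\nu_j}\Psi\pmod{I'^{\,\nu_j+1}},
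\]
with $\Psi$ homogeneous of weight $\beta_j$. By \eqref{eq:minimal},
\[
E_{\nu'}\cdot\chi'\big((1-z^{\beta_j})[\OO_{U'}]\big)\notin\mathfrak a.
\]
The class $(1-z^{\beta_j})[\OO_{U'}]$ is that of the Koszul complex of $\Psi$, and so it comes from the zero scheme of $\Psi$ on $U'$. Hence there is a homogeneous prime ideal $I''\supset I'+(\Psi)$, defining a subscheme $Z\subset U'$, with $E_{\nu'}\chi'[\OO_Z]\notin\mathfrak a$. The restriction to $Z$ has level $\nu'$, by \eqref{eq:improve} and because $\pi,\Psi\in I''$, and it is essential. The lemma follows by induction.
\end{proof}

Now fix a minimal essential model of level $(n_1,\ldots,n_s)$. For this level, $E_\nu=1$. We claim that $U$ is geometrically integral. Otherwise its normalization $U_1$ is a scheme over a finite extension $k'\neq k$. Since $\ell$ divides $[k':k]$, Lemma \ref{lem:tower} (i) then contradicts \eqref{eq:minimal}.

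Consider the variety $\mathcal A:=\Spec R[t_{i,c}]$, with new variables $t_{i,c}$ for each $T_i$ and $0<c<b$, and the substitution
\begin{equation}\label{eq:arc}
T_i\mapsto[T_i]+\sum_{0<c<b}[t_{i,c}]\pi^c.
\end{equation}
After this substitution, the digits of $\xi_a$ are functions on the perfection of $\mathcal A$. For $\mu\in\Sigma$, let $\mathcal A_\mu\subset\mathcal A$ be the closed subset where the first $\mu_a$ digits of $\xi_a$ vanish, for all $a$.

At a $k$-rational point of $\mathcal A$, \eqref{eq:arc} defines a homomorphism $\OO[T]\to\OO$ which maps $I$ into $(\pi)$. Hence it maps $\xi$ to a vector $x\in\OO^N$ with $v(\Phi_j(x))\geq n_j$ for all $j$. By hypothesis, the sets $\mathcal A_\mu$ therefore cover $\mathcal A(k)$. But $\mathcal A$ is geometrically integral, so $\mathcal A(k)$ is dense and $\mathcal A=\mathcal A_\mu$ for one $\mu\in\Sigma$.

At any geometric point of $Y$, the map $\tau$ agrees modulo $\pi^b$ with the substitution \eqref{eq:arc} at some geometric point of $\mathcal A$. So \eqref{eq:tau} shows that $Y$ lies over $J_\mu$. Lemma \ref{lem:tower} (ii) gives $\chi(G(U))\subset P_\mu\R\subset\mathfrak a$, and the model is not essential. This contradiction proves Theorem \ref{thm:congruences}.\qed

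\section{Chains of rational curves}\label{sec:chains}

We fix the prime $\ell$ and the degrees $d_1,\ldots,d_r$, and set $d:=\max_td_t$. For an integer $j\geq1$, we write $j_\ell$ for the largest power of $\ell$ dividing $j$. It is the order of vanishing of $1-\zeta^j\in\FF_\ell[\zeta]$ at $\zeta=1$.

\subsection{The equations}\label{subsec:equations}

Let $e\geq3$. Let $\Lambda$ have the basis $\epsilon_1,\ldots,\epsilon_{e-1}$, and put $\epsilon_0:=\epsilon_e:=0$. We define
\[
\gamma_i:=2\epsilon_i-\epsilon_{i-1}-\epsilon_{i+1},\qquad 0<i<e.
\]
The $\epsilon_i$ and $\gamma_i$ with $0<i<e$ are primitive. For $1\leq t\leq r$ and $0<j<d_te$ we write $j=d_ti+c$ with $0\leq c<d_t$ and set
\[
\beta_{t,j}:=(d_t-c)\epsilon_i+c\,\epsilon_{i+1}.
\]
We regard elements of $\Lambda$ as linear forms on the group of integer vectors $M=(M_0,\ldots,M_e)$ with $M_0=M_e=0$, via $\epsilon_i(M)=M_i$.

\begin{definition}
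A \emph{system of type $(A,B,C)$} over a field consists of blocks of variables $a_i$ and $u_i$ for $0<i<e$, together with homogeneous equations in these variables. The block $a_i$ has $A_i\geq1$ variables of weight $\epsilon_i$, the block $u_i$ has $B_i\geq1$ variables of weight $\gamma_i$, and for each pair $(t,j)$ there are $C_{t,j}$ equations of weight $\beta_{t,j}$. A point $(a,u)$ is called \emph{stable} if $(a_i,u_i)\neq0$ for every $i$.
\end{definition}

Let $X=V(F_1,\ldots,F_r)\subset\PP^n_L$, and let $a_0,a_e\in L^{n+1}$ represent two points of $X(L)$. We attach to them a system with $A_i=n+1$ and $B_i=C_{t,j}=1$. Choose a $d_t$-linear form $\tilde F_t$ with $\tilde F_t(x,\ldots,x)=F_t(x)$. Writing $c_+:=\max(c,0)$, we set
\begin{equation}\label{eq:Phi}
\Phi_{t,j}:=\sum_{i_1+\ldots+i_{d_t}=j}\tilde F_t(a_{i_1},\ldots,a_{i_{d_t}})\prod_{0<h<e}u_h^{\sum_c(i_c-h)_+-(j-d_th)_+},
\end{equation}
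where $0\leq i_c\leq e$. The exponent of $u_h$ is nonnegative. It is zero if and only if all $i_c\leq h$ or all $i_c\geq h$. For $j=0$ and $j=d_te$ the formula gives $F_t(a_0)=0$ and $F_t(a_e)=0$.

The monomial $\prod_hu_h^{(i-h)_+}$ has weight $i\epsilon_1-\epsilon_i$. By linear interpolation, $\prod_hu_h^{(j-d_th)_+}$ has weight $j\epsilon_1-\beta_{t,j}$. It follows that $\Phi_{t,j}$ is homogeneous of weight $\beta_{t,j}$.

The variables and the stability condition are those of Jinzenji's toric compactification of the space of two-pointed rational curves in $\PP^n$, see \cite{Jinzenji} and \cite{Saito}. We only need the following property.

\begin{lemma}\label{lem:chain}
If the equations $\Phi_{t,j}=0$ have a stable solution over $L$, then the points $[a_0],[a_e]\in X(L)$ are $R$-equivalent.
\end{lemma}

\begin{proof}
Let $i'<i''$ be consecutive elements of the set $\{0,e\}\cup\{i\mid u_i=0\}$. By stability, $a_{i'}$ and $a_{i''}$ are nonzero. For $d_ti'\leq j\leq d_ti''$, only terms with $i'\leq i_c\leq i''$ for all $c$ contribute to \eqref{eq:Phi}, and these terms involve only the $u_h$ with $i'<h<i''$. So if we set
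\[
x(\lambda):=\sum_{i=i'}^{i''}a_i\lambda^i\prod_{i'<h<i''}u_h^{(i-h)_+},
\]
then
\[
F_t(x(\lambda))=\sum_{j=d_ti'}^{d_ti''}\Phi_{t,j}\,\lambda^j\prod_{i'<h<i''}u_h^{(j-d_th)_+}=0.
\]
Hence $x(\lambda)$ defines a morphism $\PP^1_L\to X$ with $0\mapsto[a_{i'}]$ and $\infty\mapsto[a_{i''}]$.
\end{proof}

\subsection{Systems without stable solutions}

We say that a type $(A,B,C)$ is \emph{degenerate} if, in the ring $\FF_\ell[\Lambda]$, the element
\[
\mathcal E:=\prod_{t,j}(1-z^{\beta_{t,j}})^{C_{t,j}}
\]
lies in the ideal
\[
\mathfrak b:=\big((1-z^{\epsilon_i})^{A_i}(1-z^{\gamma_i})^{B_i}\mid0<i<e\big).
\]

If $K$ is local, the valuation ring of $K_\ell$ is a henselian excellent discrete valuation ring, and its completion $\OO$ satisfies the assumptions of \S\ref{subsec:intro_congruences}. We use Greenberg's theorem (\cite{Greenberg}) in the following form. For any system of polynomial equations over the valuation ring of $K_\ell$ there is an integer $c\geq2$ such that every solution modulo $\pi^c$ is congruent modulo $\pi^2$ to an exact solution.

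\begin{proposition}\label{prop:degenerate}
Assume that a system of type $(A,B,C)$ over $K_\ell$ has no stable solution.
\begin{enumerate}[(i)]
\item If $K$ is finite, then $(A,B,C)$ is degenerate.
\item If $K$ is local, there is a constant $c$ such that the type
\[
\big(A_iM_i,\;B_i\gamma_i(M),\;C_{t,j}(\beta_{t,j}(M)+c)\big)
\]
is degenerate for every $M$ with $M_i>0$ and $\gamma_i(M)>0$ for $0<i<e$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i) we apply Theorem \ref{thm:congruences} with $\OO=K_\ell[[\pi]]$ and all $n_j=1$. Every solution modulo $\pi$ lies in one of the lattices defined by $(a_i,u_i)\equiv0\pmod\pi$.

For (ii) we may assume that the equations have integral coefficients. Let $c$ be given by Greenberg's theorem. The valuation of a block means the minimum of the valuations of its entries. By Theorem \ref{thm:congruences} it suffices to prove the following claim. If $(a,u)$ is a point over $\OO$ at which every equation of weight $\beta_{t,j}$ has valuation $\geq\beta_{t,j}(M)+c$, then
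\begin{equation}\label{eq:lattice}
v(a_i)\geq M_i\quad\text{and}\quad v(u_i)\geq\gamma_i(M)\qquad\text{for some $0<i<e$.}
\end{equation}

This is clear if $(a,u)$ is not stable. Otherwise we rescale $(a,u)$ optimally by the torus, in analogy with the choice of a minimal model of a hypersurface (\cite{Kollar}, \cite{SW}). Consider the integer vectors $M'$, with $M'_0=M'_e=0$, such that
\begin{equation}\label{eq:feasible}
M'_i\leq v(a_i),\qquad\gamma_i(M')\leq v(u_i),\qquad0<i<e.
\end{equation}
The zero vector is one of them. They are bounded from above: $M_i'$ is bounded wherever $a_i\neq0$, and at the remaining indices $u_i\neq0$, so that $i\mapsto M'_i-c'i(e-i)$ is convex there, for a constant $c'$ independent of $M'$. Choose $M'$ with $\sum_iM'_i$ maximal. Increasing $M_i'$ by one increases $\gamma_i(M')$ by two and increases no other $\gamma_h(M')$. So for each $i$ we have $v(a_i)=M_i'$ or $v(u_i)\leq\gamma_i(M')+1$.

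This means that the point $(\pi^{-M'_i}a_i,\pi^{-\gamma_i(M')}u_i)_i$ is integral, and that none of its $e-1$ pairs of blocks vanishes modulo $\pi^2$. By the choice of $c$ it is not a solution modulo $\pi^c$. By homogeneity we get $\beta_{t,j}(M')>\beta_{t,j}(M)$ for some $(t,j)$. Therefore the maximum of $M'_i-M_i$ is positive. At an index $i$ where it is attained we have $\gamma_i(M'-M)\geq0$, and \eqref{eq:lattice} follows from \eqref{eq:feasible}.
\end{proof}

\subsection{Some inequalities}

\begin{lemma}\label{lem:criterion}
Let $e>\max(2,d)$ be a power of $\ell$. Assume that $B_1=\ldots=B_{e-2}=1$ and that
\begin{equation}\label{eq:criterion}
\sum_t\sum_{d_ti<j<d_te}C_{t,j}\,j_\ell-\sum_{i<h<e}A_h\,h_\ell<eB_{e-1},\qquad0\leq i<e.
\end{equation}
Then the type $(A,B,C)$ is not degenerate.
\end{lemma}

\begin{proof}
We work in the localization $\mathcal S$ of $\FF_\ell[\Lambda]$ at the augmentation ideal, a regular local ring of dimension $e-1$. Set
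\[
\zeta:=z^{\epsilon_1},\qquad c_i:=1-z^{\gamma_i},\qquad H_i:=\prod_{0<h\leq i}(1-z^{\epsilon_h})^{A_h}.
\]
Modulo $c_1,\ldots,c_{i-1}$ we have $z^{\epsilon_h}\equiv\zeta^h$ for $h\leq i$. Moreover, for $i<e$, the elements $H_{i-1}c_1,\ldots,H_{i-1}c_{i-1}$ lie in $\mathfrak b$. This gives the following rule, valid for $0<i<e$:
\begin{equation}\label{eq:rule}
H_{i-1}z^{\epsilon_h}\equiv H_{i-1}\zeta^h\pmod{\mathfrak b},\qquad h\leq i.
\end{equation}

Write $\mathcal E=\mathcal E_1\cdots\mathcal E_e$, where $\mathcal E_i$ collects the factors with $d_t(i-1)<j\leq d_ti$. Let $\bar{\mathcal E}_i\in\FF_\ell[\zeta]$ be obtained from $\mathcal E_i$ by substituting $\zeta^h$ for $z^{\epsilon_h}$, for all $h<e$. If $i<e$, this turns $z^{\beta_{t,j}}$ into $\zeta^j$. If $i=e$, it turns it into $\zeta^{(e-1)(d_te-j)}$, and $(d_te-j)_\ell=j_\ell$ because $0<d_te-j<e$. In both cases the factor with index $(t,j)$ contributes $C_{t,j}\,j_\ell$ to the order $\ord\bar{\mathcal E}_i$ at $\zeta=1$.

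Let $\kappa$ be the least integer such that the rational functions
\[
g_i:=(1-\zeta)^\kappa\prod_{0<h\leq i}\frac{\bar{\mathcal E}_h}{(1-\zeta^h)^{A_h}},\qquad0\leq i<e,
\]
are all regular at $\zeta=1$. We claim that $(1-\zeta)^\kappa\mathcal E_1\cdots\mathcal E_i\equiv H_ig_i$ modulo $\mathfrak b\mathcal S$, for $0\leq i<e$. This is trivial for $i=0$, and two applications of \eqref{eq:rule} give the induction step:
\[
H_{i-1}g_{i-1}\mathcal E_i\equiv H_{i-1}g_{i-1}\bar{\mathcal E}_i=H_{i-1}(1-\zeta^i)^{A_i}g_i\equiv H_ig_i.
\]
Using \eqref{eq:rule} once more we obtain
\begin{equation}\label{eq:Hg}
(1-\zeta)^\kappa\mathcal E\equiv H_{e-1}\,g,\qquad g:=g_{e-1}\bar{\mathcal E}_e.
\end{equation}
By the choice of $\kappa$ we have $\ord g_i=0$ for some $i$. For this $i$, the left hand side of \eqref{eq:criterion} equals $\ord g$. So $\ord g<eB_{e-1}$, and $g$ is nonzero in
\[
\mathcal S/(c_1,\ldots,c_{e-2},c_{e-1}^{B_{e-1}})=\FF_\ell[\zeta]/(1-\zeta^e)^{B_{e-1}}=\FF_\ell[\zeta]/(1-\zeta)^{eB_{e-1}}.
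\]

Any choice of one element from each pair $\{\epsilon_i,\gamma_i\}$ is linearly independent, because the Cartan matrix of type $\mathrm A_{e-1}$ is positive definite. Hence the $e-1$ generators of $\mathfrak b$ form a system of parameters of $\mathcal S$. They are a regular sequence in any order, and this remains true if some of the factors $(1-z^{\epsilon_i})^{A_i}$ are omitted. Inserting these factors one at a time, we see that multiplication by $H_{e-1}$ embeds the ring displayed above into $\mathcal S/\mathfrak b\mathcal S$. Now \eqref{eq:Hg} shows that $\mathcal E\notin\mathfrak b$.
\end{proof}

The next lemma explains the exponent in \eqref{eq:main}.

\begin{lemma}\label{lem:inequality}
Let $\alpha\geq0$ be an integer with $\sum_td_t^{\alpha+1}\leq n$. If $e$ is a sufficiently large power of $\ell$, then
\begin{equation}\label{eq:inequality}
\sum_t\sum_{d_ti<j<d_te}j^\alpha j_\ell-(n+1)\sum_{i<h<e}h^\alpha h_\ell<e^{\alpha+1},\qquad0\leq i<e.
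\end{equation}
\end{lemma}

\begin{proof}
Let $D$ denote the left hand side, and put $s:=e-i\geq1$. We have $j_\ell=\sum_{Q\mid j}\varphi(Q)$, where $Q$ runs over the powers of $\ell$ and $\varphi$ is Euler's function. So $D=\sum_Q\varphi(Q)D_Q$, with
\[
D_Q:=\sum_t\sum_{\substack{d_ti<j<d_te\\Q\mid j}}j^\alpha-(n+1)\sum_{\substack{i<h<e\\Q\mid h}}h^\alpha.
\]
If $j$ occurs in the first sum, then $Q<de$, and $\min(Q,e)$ divides the positive integer $d_te-j<ds$. This forces $Q<d^2s$. The same holds for the second sum. Hence $D_Q=0$ for $Q\geq d^2s$.

Comparing the sums with integrals, and using $n+1-\sum_td_t^{\alpha+1}\geq1$, we get
\[
QD_Q\leq-\int_i^ex^\alpha\,dx+c_1Qe^\alpha\leq-\frac{se^\alpha}{\alpha+1}+c_1Qe^\alpha,
\]
where $c_1:=n+1+\sum_td_t^\alpha$. There are at least $\log_\ell s$ powers $Q<d^2s$, their sum is less than $2d^2s$, and $1/2\leq\varphi(Q)/Q\leq1$. Therefore
\[
D\leq e^\alpha\cdot s\Big(2c_1d^2-\frac{\log_\ell s}{2(\alpha+1)}\Big)\leq c_2e^\alpha,
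\]
with a constant $c_2$ independent of $s$ and $e$. So \eqref{eq:inequality} holds as soon as $e>c_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:R}}

We pass from $L$ to $K_\ell$ by the method of Tsen and Lang. Let $L_1\subset L$ be a finite-dimensional $K_\ell$-subspace which contains $1$, a set of generators of the field $L$, and the coefficients of the $\tilde F_t$. Let $L_0:=K_\ell$, and let $L_T$ be the span of all products of $T$ elements of $L_1$. Then
\[
h(T):=\dim L_T\sim c_0T^m\qquad(T\to\infty)
\]
for some $c_0>0$.

We first show that $X(L)\neq\emptyset$. For $x\in L_T^{n+1}$, the equation $F_t(x)=0$ amounts to $h(d_tT+1)$ forms of degree $d_t$ over $K_\ell$, in $(n+1)h(T)$ variables. Suppose that they have no nontrivial common zero. If $K$ is local, Greenberg's theorem gives a constant $c$ such that every solution modulo the powers $\pi^{d_tM+c}$ is divisible by $\pi^M$, for all $M\geq0$. We apply Theorem \ref{thm:congruences} with $\Lambda=\ZZ$ and compare orders at $z=1$ modulo $\ell$. This gives
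\[
(n+1)h(T)M\leq\sum_th(d_tT+1)(d_tM+c)(d_t)_\ell.
\]
Letting $M\to\infty$ and then $T\to\infty$, we get a contradiction with \eqref{eq:main}. If $K$ is finite, we take $\OO=K_\ell[[\pi]]$ and congruences modulo $\pi$. We get $(n+1)h(T)\leq\sum_th(d_tT+1)(d_t)_\ell$, which is again impossible for large $T$.

Now let $a_0,a_e\in L^{n+1}$ represent two points of $X(L)$. We may assume that their coordinates lie in $L_1$. Fix a power $e>\max(2,d)$ of $\ell$ such that \eqref{eq:inequality} holds for $\alpha:=\delta-1$. Suppose that the two points are not $R$-equivalent. By Lemma \ref{lem:chain}, the system \eqref{eq:Phi} has no stable solution.

Let $M_i:=Ti$ for $i<e$ and $M_e:=0$. Then $\gamma_i(M)=0$ for $i\leq e-2$, $\gamma_{e-1}(M)=Te$ and $\beta_{t,j}(M)\leq Tj$. We restrict the variables to
\[
a_i\in L_{Ti}^{n+1},\qquad u_1,\ldots,u_{e-2}\in L_0,\qquad u_{e-1}\in L_{Te}.
\]
By homogeneity, $\Phi_{t,j}$ then takes values in $L_{Tj+d+1}$. Choosing bases, we obtain a system over $K_\ell$ without stable solutions, of type
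\begin{equation}\label{eq:type}
\begin{gathered}
A_i=(n+1)h(Ti),\qquad C_{t,j}=h(Tj+d+1),\\
B_1=\ldots=B_{e-2}=1,\qquad B_{e-1}=h(Te).
\end{gathered}
\end{equation}

Assume that $K$ is finite, so that $\alpha=m$. After division by $c_0T^m$, the two sides of \eqref{eq:criterion} converge to the two sides of \eqref{eq:inequality} as $T\to\infty$. So for large $T$ the type \eqref{eq:type} is not degenerate, by Lemma \ref{lem:criterion}. This contradicts Proposition \ref{prop:degenerate} (i).

Assume that $K$ is local, so that $\alpha=m+1$. In the same way, we can fix $T$ such that
\begin{equation}\label{eq:local}
\sum_t\sum_{d_ti<j<d_te}C_{t,j}\,j\,j_\ell-\sum_{i<h<e}A_h\,h\,h_\ell<e^2B_{e-1},\qquad0\leq i<e.
\end{equation}
We apply Proposition \ref{prop:degenerate} (ii) to the vector $M'$ with $M'_i:=T'i-\binom i2$ for $i<e$ and $M_e':=0$. It satisfies $\gamma_i(M')=1$ for $i\leq e-2$. As $T'\to\infty$ we have
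\[
M_i'=T'i+O(1),\qquad\gamma_{e-1}(M')=T'e+O(1),\qquad\beta_{t,j}(M')+c\leq T'j+O(1).
\]
So by \eqref{eq:local}, the degenerate type given by the proposition satisfies the hypotheses of Lemma \ref{lem:criterion} for large $T'$. This contradiction concludes the proof of Theorem \ref{thm:R}.\qed

\subsection{Proof of Theorem \ref{thm:main}}

For a prime $\ell$, let $E_\ell$ be a compositum of $E$ and $K_\ell$. It is a union of finite extensions of $E$ of degree prime to $\ell$. Theorem \ref{thm:R} applies to $E_\ell$ and to all its finite extensions. In particular, there is a point $x\in X(E_\ell)$, and so $X$ has a closed point of degree prime to $\ell$. As $\ell$ is arbitrary, the degree map is surjective.

Let $P$ be a closed point of $X_{E_\ell}$, with residue field $L$. It is the image of a point of $X(L)$, which is $R$-equivalent to $x$. Pushing forward along $X_L\to X_{E_\ell}$ shows that $P$ is rationally equivalent to $[L:E_\ell]\cdot x$. Hence $A_0(X_{E_\ell})=0$. Every element of $A_0(X)$ therefore vanishes over a finite extension of $E$ of degree prime to $\ell$, and so it is killed by an integer prime to $\ell$. Since this holds for all $\ell$, we have $A_0(X)=0$.\qed

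\section{Examples}

We give two examples concerning the bound \eqref{eq:main} and the length of the chains. In both, $K$ is a local field.

\subsection{Reduced norms}

Let $D$ be a central division algebra of degree $d\geq2$ over $K$. Its reduced norm defines a hypersurface of degree $d$ in $\PP^{d^2-1}_K$. If $\ell$ divides $d$ and $D$ has $\ell$-power degree, then $D$ remains a division algebra over every extension of degree prime to $\ell$, and so all closed points of this hypersurface have degree divisible by $\ell$. Thus $n$ cannot be replaced by $n+1$ on the right hand side of \eqref{eq:main}. The example concerns surjectivity; we make no claim about the best bound for the vanishing of $A_0(X)$ alone.

\subsection{A cubic without lines}\label{subsec:no_lines}

Take $d=\ell=3$, and let $X\subset\PP(D\oplus K)=\PP^9_K$ be the cubic $\mathrm{Nrd}(g)=w^3$. It satisfies \eqref{eq:low}. The hyperplane section $w=0$ has no point over any extension of degree prime to $3$. So $X$ contains no line over such an extension, and Theorem \ref{thm:R} cannot be proved with chains of lines.

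For $e=3^a$, $\alpha=1$ and $i=0$, the left hand side of \eqref{eq:inequality} is
\[
3e^2-\sum_{0<h<e}h\,h_3=\Big(3-\frac a3\Big)e^2.
\]
So for cubics in $\PP^9$ our criterion requires $e\geq3^7$. It is the term $-a/3$, which grows like $\log e$, that allows us to reach the bound \eqref{eq:low}.

\end{document}
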